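\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dGP}{d_{\mathrm{GP}}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cA}{\mathscr{A}}

\begin{document}
\title{\textsc{Wide, Lean Graphs Look Locally Like Normed Spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $d$-dimensional width of a graph, which is its diameter when $d=1$, is at most of order $|V|^{1/d}$. We prove that a large graph attaining this bound up to a constant factor looks like a $d$-dimensional normed space from a positive proportion of its vertices. With positive probability its local limit is $\Z^d$-stationary and has a limit shape. Every ergodic unimodular random graph with volume $O(r^d)$ and linear width along some sequence of scales has the same structure. We deduce inverse theorems for the systolic inequality and for the planar separator theorem.
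\end{abstract}

\section{Introduction}

Benjamini and Hutchcroft \cite{BH} showed that a large graph whose volume is comparable to its diameter resembles a line around a positive proportion of its vertices. They doubted that a polynomial bound on the volume in terms of the diameter would have similar consequences without transitivity. The purpose of this paper is to show that a polynomial bound does have such consequences, in every dimension $d$, once the diameter is replaced by its $d$-dimensional analogue, the \emph{Urysohn width}.

Let $\BB_r(G,v)$ be the ball $B(v,r)$ with the metric $r^{-1}d_G$ and the uniform probability measure. Let $\BB_{\|\cdot\|}$ be the unit ball of a norm on $\R^d$ with normalised Lebesgue measure. We compare these using the \emph{Gromov-Prokhorov distance} $\dGP$, defined in Section~\ref{sec:GP}.

\begin{theorem}\label{thm:finite}
For all integers $d,k\geq1$ and every $C<\infty$ there exists $c>0$ with the following property. If $G_n=(V_n,E_n)$ are finite connected graphs with $|V_n|\to\infty$ and
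\begin{equation}\label{eq:hyp}
|V_n|\leq C\,\wid_{d,k}(G_n)^d,
\end{equation}
then there are scales $r_n\to\infty$ with $r_n\leq\log|V_n|$ and sets $A_n\subseteq V_n$ with $\liminf_n|A_n|/|V_n|\geq c$ such that
\[
\lim_{n\to\infty}\,\sup_{v\in A_n}\,\inf_{\|\cdot\|}\,\dGP\bigl(\BB_{r_n}(G_n,v),\,\BB_{\|\cdot\|}\bigr)=0,
\]
the infimum being over all norms on $\R^d$.
\end{theorem}

The width is defined as follows. For a finite set $A$ of vertices, let $K_k(A)$ be the simplicial complex whose simplices are the subsets of $A$ of diameter at most $k$. A cover has \textbf{multiplicity} at most $d$ if no point lies in more than $d$ of its members. The \textbf{width} $\wid_{d,k}(A)$ is the least $w$ such that $K_k(A)$ has a finite open cover of multiplicity at most $d$, each member of which lies in $K_k(A')$ for some $A'\subseteq A$ of diameter at most $w$. We write $\wid_{d,k}(G)$ when $A=V$. This is the Urysohn $(d-1)$-width of the complex, with diameters measured on vertices. The parameter $k$ only specifies which small holes are filled in.

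We have $\wid_{1,k}(G)=\diam(G)$, and Lebesgue's covering theorem shows that the box $\{1,\dots,n\}^d$ has $\wid_{d,d}$ of order $n$. Guth's width-volume inequality \cite{Guth}, in the form recalled in Theorem~\ref{thm:Guth}, gives $\wid_{d,k}(G)^d\leq C_{d,k}|V|$ for every finite connected graph. Thus \eqref{eq:hyp} says that this inequality is sharp up to a constant. No assumption is made on the degrees.

\medskip

For $d=1$, Theorem~\ref{thm:finite} is a version of the theorem of \cite{BH}, where uniformly integrable degrees are assumed and the conclusion holds in the Gromov-Hausdorff sense with the optimal constant $c=1/C$. For transitive graphs, the theorems of Gromov \cite{Gromov81}, Pansu \cite{Pansu}, and Benjamini, Finucane and Tessera \cite{BFT} identify scaling limits under polynomial growth alone.

The closest results without symmetry are the rectifiability theorems of geometric measure theory. These concern integral currents \cite{AK}, metric manifolds \cite{BMW}, and compact spaces with topological dimension $d$ and finite $d$-dimensional Hausdorff measure \cite{Bate,DL,BW}. They describe infinitesimal scales, so they are vacuous for a fixed complex. Applied to a rescaled limit, they do not see the bounded scales that Theorems~\ref{thm:BS} and \ref{thm:unimod} below describe. We do not use them, but our proof shares with Bate's \cite{Bate} the idea that a Lipschitz map can be perturbed off most of its values unless the space has a flat part.

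\medskip

Two examples explain the form of the statement. The width cannot be replaced by the diameter when $d=2$: a comb spanning the $n\times n$ box has volume $n^2$ and diameter of order $n$, but it is a tree. Nor can one ask for Gromov-Hausdorff closeness. Attach to each vertex of the $n\times n$ box an independent path, of length at least $t$ with probability $t^{-3/2}$ for each integer $t\geq1$. The volume remains of order $n^2$, but for $1\ll r\ll n$ a typical ball of radius $3r$ contains of order $r^{1/2}$ attached paths of length $r$.

\medskip

\noindent\textbf{Unimodular random graphs and stationary sheets.}
Theorem~\ref{thm:finite} will follow from a description of local limits, for which we refer to \cite{BS,AL}. A set of connected, locally finite rooted graphs is \textbf{local} if membership is determined by the ball of some fixed radius around the root. Finite graphs $G_n$ \textbf{Benjamini-Schramm converge} to a law $\mu$ if, for each local set $\cA$, the proportion of vertices $v$ with $(G_n,v)\in\cA$ tends to $\mu(\cA)$. A law $\mu$ is \textbf{unimodular} if
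\[
\mu\Bigl[\sum_{v}f(G,\rho,v)\Bigr]=\mu\Bigl[\sum_{v}f(G,v,\rho)\Bigr]
\]
for every non-negative measurable function $f$ of doubly-rooted graphs. It is \textbf{ergodic} if it is an extreme point of the set of unimodular laws.

Write $|\cdot|$ for the $\ell^\infty$ norm on $\R^d$, and call the points of $\Z^d$ \textbf{sites}. A \textbf{coordinate map} on a graph is a map $F:V\to\Z^d$ with finite fibres such that $|F(u)-F(v)|\leq2$ for every edge $uv$. For $S\subseteq\R^d$ put $N(S)=F^{-1}(S+[-4,4]^d)$. A subgraph \textbf{lifts} a continuous path $\gamma$ from $a$ to $b$ in $\R^d$ if it contains a path from $N(a)$ to $N(b)$ whose vertices all lie in $N(\gamma)$.

We number the vertices in each fibre, so that a pair $(G,F)$ is a configuration on $\Z^d$ with a countable alphabet. A \textbf{stationary sheet} is a random pair $(G,F)$ whose law is invariant under translations of $\Z^d$, such that $\E|F^{-1}(0)|<\infty$ and such that almost surely $G$ is connected and lifts every path. Biasing by $|F^{-1}(0)|$ and choosing $\rho$ uniformly from $F^{-1}(0)$ gives a \textbf{rooted stationary sheet} $(G,\rho)$. It is unimodular, by translation invariance.

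Our two main structural results produce this $\Z^d$-symmetry from hypotheses that involve only volume and width.

\begin{theorem}\label{thm:BS}
If the graphs of Theorem~\ref{thm:finite} Benjamini-Schramm converge to $\mu$, then $\mu\geq c\nu$, where $\nu$ is the law of a rooted stationary sheet over $\Z^d$ and $c=c(d,k,C)>0$.
\end{theorem}

\begin{theorem}\label{thm:unimod}
Let $(G,\rho)$ be an ergodic unimodular random rooted graph. Suppose that for some $d$, $k$ and $C$,
\[
\limsup_{r\to\infty}\ \P\Bigl(|B(\rho,4r)|\leq Cr^d\ \text{ and }\ \wid_{d,k}\bigl(B(\rho,r)\bigr)\geq r/C\Bigr)>0.
\]
Then $(G,\rho)$ has the law of a rooted stationary sheet over $\Z^d$.
\end{theorem}

The large-scale geometry of a sheet is Euclidean in the following sense.

\begin{theorem}\label{thm:sheet}
Let $(G,\rho)$ be a rooted stationary sheet over $\Z^d$ with coordinate map $F$.
\begin{enumerate}
\item Almost surely there is a norm on $\R^d$ such that $\dGP(\BB_r(G,\rho),\BB_{\|\cdot\|})\to0$ as $r\to\infty$.
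\item Almost surely $r^{-d}|B(\rho,r)|$ converges to a positive, finite limit.
\item Suppose that $\E\deg(\rho)<\infty$, and let $X$ be simple random walk from $\rho$. Then the conditional law of $(n^{-1/2}F(X_{\lfloor nt\rfloor}))_{t\geq0}$ given $(G,F,\rho)$ converges in probability to the law of a Brownian motion with non-degenerate covariance.
\end{enumerate}
\end{theorem}

Together, Theorems~\ref{thm:unimod} and \ref{thm:sheet} give a dichotomy for ergodic unimodular graphs with $|B(\rho,r)|=O(r^d)$. Either $\wid_{d,k}(B(\rho,r))/r\to0$ in probability for every $k$, or the graph has a $d$-dimensional limit shape and exact volume asymptotics. In particular, information along one sequence of scales determines the behaviour at all large scales, as it does for groups. By Lebesgue's covering theorem, the second alternative includes every bounded degree ergodic unimodular graph that is roughly isometric to $\Z^d$.

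Polynomial growth alone does not force a limit shape: the uniform infinite planar quadrangulation has a random scaling limit \cite{CLG}. The hypothesis of Theorem~\ref{thm:BS} also cannot be relaxed by any unbounded factor. If we attach a path of length $\omega(n)\to\infty$ to every vertex of $\{1,\dots,n\}^d$, the local limit is $\Z$.

\medskip

We give two applications. Recall that a closed manifold is \textbf{essential} if its fundamental class, with integer or mod $2$ coefficients, has non-zero image in the homology of its fundamental group. Tori and real projective spaces are examples. The \textbf{systole} of a triangulation is the length of its shortest non-contractible edge loop. The following result describes the graphs for which Gromov's systolic inequality \cite{Gromov83} or the Lipton-Tarjan separator theorem \cite{LT} is sharp up to a constant.

\begin{corollary}\label{cor}
The conclusions of Theorems~\ref{thm:finite} and \ref{thm:BS} remain true if \eqref{eq:hyp} is replaced by either of the following.
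\begin{enumerate}
\item $G_n$ is the $1$-skeleton of a triangulated essential $d$-manifold, and $|V_n|\leq C\operatorname{systole}^d$.
\item $d=2$, the graph $G_n$ is planar, and $|V_n|\leq C\operatorname{treewidth}(G_n)^2$.
\end{enumerate}
\end{corollary}

Thus a convergent sequence of planar graphs has separators of size $o(\sqrt{|V_n|})$ unless its limit has a two-dimensional limit shape with positive probability.

\subsection{The Gromov-Prokhorov distance}\label{sec:GP}

Let $X$ and $Y$ be compact metric spaces with base points $x_0,y_0$ and Borel probability measures. The \textbf{distortion} of a set $\mathscr R\subseteq X\times Y$ is the supremum of $|d_X(x,x')-d_Y(y,y')|$ over $(x,y),(x',y')\in\mathscr R$. We let $\dGP(X,Y)$ be the infimum of those $\eps>0$ for which there are a Borel set $\mathscr R\ni(x_0,y_0)$ of distortion at most $\eps$ and a coupling of the two measures giving $\mathscr R$ mass at least $1-\eps$. This is a pointed form of the distance studied in \cite{GPW}. Small distance means that the spaces are nearly isometric, with nearly the same measure, after a small proportion of each is discarded. Balls are always pointed at their centres.

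\section{Proof}

The main difficulty is that the hypothesis provides no map to $\R^d$. We construct one in Proposition~\ref{prop:width}. Viewing the graph from a random site in the target then produces the stationarity, and ergodic theory does the rest.

\medskip

\noindent\textbf{Known results.} The $d$-dimensional Hausdorff \textbf{content} of a subset of a metric space is the infimum of $\sum_ir_i^d$ over its covers by balls of radii $r_i$. The following form of Guth's inequality is due to Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR}; see also Papasoglu \cite{Pap}.

\begin{theorem}\label{thm:Guth}
For each $d\geq1$ there exists $\eps_d>0$ such that if every ball of radius $R$ in a compact metric space has content at most $\eps_dR^d$, then the space has a finite open cover of multiplicity at most $d$ by sets of diameter at most $2R$.
\end{theorem}

We use Kingman's subadditive ergodic theorem and the multiparameter ergodic theorem \cite{Krengel}. The latter says that if $(Z_y)_{y\in\Z^d}$ is stationary, ergodic and integrable, then almost surely $r^{-d}\sum_{y\in rB}Z_y\to\operatorname{vol}(B)\,\E Z_0$ for every box $B\subseteq\R^d$. For item 3 of Theorem~\ref{thm:sheet} we also need the following result \cite{KV,DFGW}.

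\begin{theorem}\label{thm:KV}
Let $(\omega_n)$ be a stationary, ergodic, reversible Markov chain, and let $\xi$ be a bounded, measurable, antisymmetric function from pairs of states to $\R^d$. The conditional law of $(n^{-1/2}\sum_{i<nt}\xi(\omega_i,\omega_{i+1}))_{t\geq0}$ given $\omega_0$ converges in probability to that of a Brownian motion. Its covariance $\Sigma$ satisfies
\[
a\cdot\Sigma a=\inf_\psi\E\bigl[(a\cdot\xi(\omega_0,\omega_1)+\psi(\omega_1)-\psi(\omega_0))^2\bigr],
\]
where $\psi$ ranges over bounded measurable functions.
\end{theorem}

\noindent\textbf{Essential maps.} Write $Q(y,\ell)=y+(-\ell,\ell)^d$. A continuous map $F$ from a compact metric space to $\R^d$ is \textbf{essential} over an open cube $Q$ if every continuous map that agrees with $F$ outside $F^{-1}(Q)$ has $Q$ in its image. Clearly $F$ is then essential over every cube contained in $Q$.

Given a graph with a coordinate map, say that a site $y$ is \textbf{$L$-covered} if, for every integer $1\leq\ell\leq L$, a single connected component of the subgraph induced by $N(\overline{Q(y,\ell)})$ lifts every path in $Q(y,\ell)$. This depends only on the configuration in a finite window around $y$.

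\begin{lemma}\label{lem:ess}
\begin{enumerate}
\item If $F$ is not essential over $Q(a,\ell)$, there is a continuous map $F'$ that omits $a$, agrees with $F$ outside $F^{-1}(Q(a,\ell))$, and satisfies $|F'-F|\leq2\ell$.
\item Let $G$ be a finite graph, and let $F:V\to\Z^d$ satisfy $|F(u)-F(v)|\leq2$ whenever $d_G(u,v)\leq k$. If the affine extension of $F$ to $K_k(V)$ is essential over $Q(y,L)$, then $y$ is $L$-covered.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1, write $Q=Q(a,\ell)$ and take a modification of $F$ that omits some $b\in Q$. On $F^{-1}(\overline Q)$, compose it with the nearest-point projection to $\overline Q$, and then with a homeomorphism of $\overline Q$ that fixes the boundary and sends $b$ to $a$.

For item 2, let $Q=Q(y,\ell)$ with $\ell\leq L$. The polyhedron $F^{-1}(\overline Q)$ has finitely many components. The restriction of $F$ to one of them, say $X$, is essential over $Q$, since otherwise the maps given by item 1 would combine to a modification of $F$ omitting $y$.

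Let $\gamma:[0,1]\to Q$ be a path from $a$ to $b$, and let $Y=X\cap F^{-1}(\gamma([0,1]))$. We claim that a connected subset of $Y$ meets both $F^{-1}(a)$ and $F^{-1}(b)$. If not, then since $Y$ is compact it is a disjoint union of closed sets $Y_0\supseteq Y\cap F^{-1}(a)$ and $Y_1\supseteq Y\cap F^{-1}(b)$. Take a continuous $h:X\to[0,1]$ that equals $1$ on $Y_0$ and on $X\cap F^{-1}(\partial Q)$, and equals $0$ on $Y_1$. The map
\[
F'(x)=F(x)+b-\gamma(h(x))
\]
agrees with $F$ on $X\cap F^{-1}(\partial Q)$. If $F'(x)=b$ then $F(x)=\gamma(h(x))$, so $x\in Y$. For $x\in Y_0$ this gives $F(x)=b$, and for $x\in Y_1$ it gives $F(x)=a$. Both are impossible, so $F'$ omits $b$. This contradiction proves the claim.

To a connected set $Z\subseteq K_k(V)$, associate the vertices that have positive barycentric coordinate at some point of $Z$, together with all geodesics of length at most $k$ between them. This is a connected subgraph of $G$. Its vertices lie in $N(F(Z))$, and it increases with $Z$. By the claim, the subgraph associated to $X$ lifts every path in $Q$.
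\end{proof}

\noindent\textbf{From width to coordinates.} The next proposition is the heart of the paper. The exponential shifts in its proof come from the graph decomposition of Miller, Peng and Xu \cite{MPX}.

\begin{proposition}\label{prop:width}
For every $d$ and $C$ there exists $c>0$ such that the following holds for each $L\geq1$ and all $w\geq w_0(d,C,L)$. If $G$ is a finite connected graph with $|V|\leq Cw^d$ and $\wid_{d,1}(G)\geq w$, then $G$ has a coordinate map whose affine extension to $K_1(V)$ is essential over $Q(y,L)$ for at least $cw^d$ sites $y$.
\end{proposition}

\begin{proof}
Suppose there is no such map. We will construct a cover of $K=K_1(V)$ that contradicts the bound on the width. Put $r=w/20$ and $\ell=L+1$. Let $\eps>0$ be a small constant, to be chosen in Step 4 in terms of $d$ and $C$ only, and set
\[
m=\lceil20^dC/\eps\rceil+d+2,\qquad\lambda=\frac{\log(10m)}{r},\qquad c=\frac1{10\,m^{d+1}(20\log(10m))^d}.
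\]
Asymptotic notation refers to $w\to\infty$ with $d,C,L,\eps$ fixed.

In barycentric coordinates, define
\[
d_K(x,x')=\max_{u\in V}\Bigl|\sum_{v}(x_v-x_v')\,d_G(v,u)\Bigr|.
\]
This extends $d_G$, and $d_K(x,p)=\sum_vx_vd_G(v,p)$ for each vertex $p$. That sum equals $1-x_p$ if $x_p>0$ and is at least $1$ otherwise. Hence $d_K$ separates points, and is a metric inducing the topology of $K$. The sets $\operatorname{St}(v)=\{x:d_K(x,v)\leq1\}$, for $v\in V$, cover $K$.

\medskip
\emph{Step 1: centres.} Choose vertices $p_1,p_2,\dots$ for as long as possible so that $B(p_j,r)$ contains more than $\eps r^d$ vertices outside the earlier balls. At most $m$ are chosen, and we add arbitrary vertices to make exactly $m$. Let $P=\{p_1,\dots,p_m\}$ and $W=V\setminus\bigcup_jB(p_j,r)$. Then
\begin{equation}\label{eq:light}
|W\cap B(v,r)|\leq\eps r^d\qquad\text{for every }v\in V.
\end{equation}

\emph{Step 2: random shifts.} Let $\delta_1,\dots,\delta_m$ be independent exponential random variables of rate $\lambda$. Put $u_j(x)=\delta_j-d_K(x,p_j)$, and let $t_1(x)\geq\dots\geq t_m(x)$ be these values in decreasing order. All these functions are $1$-Lipschitz.

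Fix $x$, and condition on the indices of the $i$ largest values and on all the other shifts. By memorylessness, the $i$ largest values exceed $t_{i+1}(x)$ by independent amounts, each of which stochastically dominates an exponential of rate $\lambda$. Therefore
\begin{equation}\label{eq:gaps}
\P\bigl(t_1(x)-t_{i+1}(x)\leq s\bigr)\leq(\lambda s)^i,\qquad\P\bigl(t_i(x)-t_{i+1}(x)\leq s\bigr)\leq i\lambda s.
\end{equation}
Let $g=t_1-t_{d+1}$ and $Y(v)=(1+r/g(v))^{d-1}$. Call a vertex $v$ \emph{exceptional} if $g(v)\leq10\ell$ or $t_{d+1}(v)-t_{d+2}(v)\leq2$. For each set of indices $J=\{j_0<\dots<j_d\}$, define
\[
F_J=\bigl(d_K(\cdot,p_{j_i})-d_K(\cdot,p_{j_0})\bigr)_{i=1}^d,\qquad a_J=(\delta_{j_i}-\delta_{j_0})_{i=1}^d.
\]
Then $F_J$ is the affine extension of a coordinate map, and $(u_{j_i}-u_{j_0})_{i=1}^d=a_J-F_J$.

For large $w$, each of the following has probability at least $9/10$.
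\begin{enumerate}
\item[(i)] $\max_j\delta_j\leq r$.
\item[(ii)] No $F_J$ is essential over $Q(a_J,\ell)$.
\item[(iii)] $t_1-t_{d+2}>10\ell$ everywhere on $K$.
\item[(iv)] $\sum_{v\in V}Y(v)^{1+1/d}\leq C_1r^d\log^d(10m)$, where $C_1=C_1(d,C)$.
\item[(v)] The number of exceptional vertices is $o(r^d)$.
\end{enumerate}
Indeed, (i) is a union bound. If $F_J$ is essential over $Q(a_J,\ell)$, then it is essential over $Q(y,L)$ for a site $y$ nearest to $a_J$. There are fewer than $cw^d$ such sites and $a_J$ has density at most $\lambda^d$, so (ii) fails with probability at most $m^{d+1}cw^d\lambda^d=1/10$. By \eqref{eq:gaps}, (iii) fails with probability at most $|V|(\lambda(10\ell+2))^{d+1}=o(1)$. Next, $(d-1)(1+1/d)=d-1/d<d$, so \eqref{eq:gaps} bounds $\E Y(v)^{1+1/d}$ by $(\lambda r)^d$ times a constant depending on $d$. It also shows that each vertex is exceptional with probability $o(1)$. Markov's inequality gives (iv) and (v). Fix shifts satisfying (i)--(v).

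\medskip
\emph{Step 3: removing ties.} We perturb the $u_j$ so that the $d+1$ largest values are never all equal. Let $F_J'$ be the modification of $F_J$ omitting $a_J$ that is given by (ii) and Lemma~\ref{lem:ess}. Consider the disjoint open sets
\[
O_J=\Bigl\{x:|F_J(x)-a_J|<\ell\ \text{ and }\ \min_{j\in J}u_j(x)>\max_{j\notin J}u_j(x)\Bigr\}.
\]
On $\overline{O_J}$ the values indexed by $J$ are within $2\ell$ of each other, so by (iii) they exceed all other values by more than $8\ell$. In particular, on $\partial O_J$ we have $|F_J-a_J|=\ell$, and hence $F_J'=F_J$.

On $O_J$ set $u_{j_i}'=u_{j_i}+(F_J-F_J')_i$ for $1\leq i\leq d$, and in all other cases set $u_j'=u_j$. These functions are continuous, and $|u_j'-u_j|\leq2\ell$. Write $t_i'$ for their ordered values. On $O_J$ the $d+1$ largest are still indexed by $J$, and they are not all equal since $F_J'\neq a_J$. Outside $\bigcup_JO_J$ nothing has changed, and by (iii) any point with $t_1=t_{d+1}$ lies in some $O_J$. Thus $t_1'>t_{d+1}'$ everywhere.

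We may therefore define a continuous partition of unity by
\[
\phi_j=\frac{(u_j'-\tau)_+}{\sum_i(u_i'-\tau)_+},\qquad\tau=\max\{t_{d+1}',\,t_1'-r\}.
\]
At most $d$ of the $\phi_j$ are positive at any point. By (i), for large $w$,
\begin{equation}\label{eq:support}
\phi_j(x)>0\quad\Longrightarrow\quad d_K(x,p_j)\leq d_K(x,P)+2r+4\ell\leq d_K(x,P)+3r.
\end{equation}
So the sets $\{\phi_j>0\}$ form a suitable cover near $P$. It remains to cover the rest of $K$ compatibly.

\medskip
\emph{Step 4: the sparse region.} Give the compact set $\Lambda=\{x:d_K(x,P)\geq r+2\}$ the metric
\[
d^*(x,x')=\max\bigl\{d_K(x,x'),\ r\|\phi(x)-\phi(x')\|_1\bigr\},
\]
which induces its usual topology. The map $\phi=(\phi_1,\dots,\phi_m)$ takes values in the $(d-1)$-skeleton of the standard simplex.

Suppose that $g(v)>10\ell$. Then $\operatorname{St}(v)$ misses every $O_J$, because $g\leq2\ell$ on $O_J$. Between $v$ and any $x\in\operatorname{St}(v)$, at most $2d$ of the numerators defining $\phi$ change, each by at most $2$. The denominator at $v$ is at least $\min\{g(v),r\}$. Hence
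\[
r\|\phi(x)-\phi(v)\|_1\leq8d\,(1+r/g(v)).
\]
If $v$ is not exceptional, then the indices of the $d+1$ largest values are moreover constant on $\operatorname{St}(v)$, so $\phi(\operatorname{St}(v))$ lies in $d+1$ faces of dimension $d-1$. It follows that $\operatorname{St}(v)\cap\Lambda$ is covered by $C_dY(v)$ sets of $d^*$-diameter at most $2$.

For exceptional $v$ the same holds with a constant $C_{d,m,L}$ in place of $C_d$. Indeed, there are at most $m^d$ faces in all, and if $g(v)\leq10\ell$ we can afford to cover all of them, since then $Y(v)\geq(r/10\ell)^{d-1}$.

Let $R=r/(4d)$. For large $w$, each ball of radius $R$ in $(\Lambda,d^*)$ is covered by the sets $\operatorname{St}(v)$ with $v\in W\cap B(v_0,r)$, for some vertex $v_0$. For any $S\subseteq V$, H\"older's inequality gives
\[
\sum_{v\in S}Y(v)\leq|S|^{1/(d+1)}\Bigl(\sum_{v\in V}Y(v)^{1+1/d}\Bigr)^{d/(d+1)}.
\]
Apply this to $W\cap B(v_0,r)$ and to the set of exceptional vertices. By \eqref{eq:light}, (iv) and (v), each such ball has content at most
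\[
C_2\,\eps^{1/(d+1)}\log^d(10m)\,r^d+o(r^d),\qquad C_2=C_2(d,C).
\]
Since $m$ is of order $1/\eps$, we can choose $\eps=\eps(d,C)$ so that the first term is at most $\eps_dR^d/2$.

Theorem~\ref{thm:Guth} now gives a finite open cover $\mathcal U$ of $\Lambda$, of multiplicity at most $d$, by sets of $d^*$-diameter at most $r/(2d)$. At every point some $\phi_j$ is at least $1/d$. So for each $U\in\mathcal U$ there is an index $j(U)$ with $\phi_{j(U)}>0$ throughout $U$.

\medskip
\emph{Step 5: merging the covers.} Intersect each $U\in\mathcal U$ with $\{d_K(\cdot,P)>r+2\}$, so that it is open in $K$. Let $\Theta=\{d_K(\cdot,P)<r+3\}$. Let $U_j$ be the union of $\Theta\cap\{\phi_j>0\}$ with all those $U\in\mathcal U$ that meet $\Theta$ and have $j(U)=j$.

The sets $U_j$, together with the members of $\mathcal U$ that miss $\Theta$, form an open cover of $K$. A point of $\Theta$ lies only in sets $U_j\subseteq\{\phi_j>0\}$, hence in at most $d$ members. A point outside $\Theta$ lies in no more members of this cover than of $\mathcal U$. So the multiplicity is at most $d$.

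For large $w$, every point of $U_j$ is within $2r$ of $P$, and hence within $5r$ of $p_j$ by \eqref{eq:support}. Thus every member of the cover has $d_K$-diameter at most $10r$, and $\wid_{d,1}(G)\leq10r+2<w$. This is the required contradiction.
\end{proof}

\noindent\textbf{Passing to the limit.} By an \textbf{$L$-tile} we mean a translate of $\{0,\dots,L-1\}^d$ by an element of $L\Z^d$.

\begin{lemma}\label{lem:limit}
Let $\sigma_n>0$ and $L_n\to\infty$ be deterministic, and let $G_n$ be random finite graphs with $|V_n|\leq C\sigma_n$. Suppose that $G_n$ has a coordinate map $F_n$ and a set $S_n$ of at least $\sigma_n$ sites such that $S_n$ is a union of $L_n$-tiles and all its sites are $L_n$-covered. Then there are a subsequence and a rooted stationary sheet, with law $\nu$, such that along this subsequence
\begin{equation}\label{eq:dom}
\liminf_{n}\ \sigma_n^{-1}\,\E\,\#\{v\in V_n:(G_n,v)\in\cA\}\geq9^{-d}\nu(\cA)\qquad\text{for every local set }\cA.
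\end{equation}
\end{lemma}

\begin{proof}
Choose $y_n$ uniformly from $S_n$ and consider $(G_n,F_n-y_n)$. Each fibre of this configuration has expected size at most $C$, and given the fibre sizes in a finite window there are only finitely many configurations there. The sequence is therefore tight. Let $(G,F)$ be a subsequential limit in distribution, so that $\E|F^{-1}(0)|\leq C$. For fixed $z\in\Z^d$ we have $|S_n\triangle(S_n+z)|=O(|S_n|/L_n)$, so $(G,F)$ is stationary.

In the limit, the origin is almost surely $L$-covered for every $L$. Hence for each $\ell$ some component of $G$ lifts every path in $Q(0,\ell)$. All these components meet the finite set $N(0)$, so a single component lifts every path in $\R^d$. There are finitely many components with this translation-invariant property. Choosing one uniformly at random gives a stationary sheet $H$. Since $H$ meets $N(0)$, its intensity $\theta=\E|H\cap F^{-1}(0)|$ is at least $9^{-d}$.

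For local $\cA$, the number of $v\in F^{-1}(0)$ with $(G,v)\in\cA$ depends only on a finite window, because $F$ is Lipschitz. By Fatou's lemma its expectation is at most the left side of \eqref{eq:dom}. On the other hand, this expectation is at least $\theta\nu(\cA)$.
\end{proof}

Lemma~\ref{lem:limit} applies to all connected graphs satisfying
\begin{equation}\label{eq:wide}
|V_n|\leq Cw_n^d\quad\text{and}\quad\wid_{d,k}(G_n)\geq w_n\to\infty,
\end{equation}
with $\sigma_n=c_1w_n^d$ for some $c_1=c_1(d,k,C)>0$. To see this, join all pairs of vertices at distance at most $k$. The resulting graph has $\wid_{d,1}\geq w_n/k$. Apply Proposition~\ref{prop:width} to it with $L=2L_n$, where $L_n\to\infty$ slowly enough. Let $S_n$ be the union of the $L_n$-tiles containing a site $y$ such that $F_n$ is essential over $Q(y,2L_n)$. Every site of $S_n$ is $L_n$-covered in $G_n$ by Lemma~\ref{lem:ess}.

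\begin{proof}[Proof of Theorem~\ref{thm:BS}]
Take $w_n=(|V_n|/C)^{1/d}$ in \eqref{eq:wide}. Then \eqref{eq:dom} gives $\mu(\cA)\geq9^{-d}c_1C^{-1}\nu(\cA)$ for every local set $\cA$. The local sets form an algebra generating the Borel $\sigma$-algebra, so the inequality holds for all Borel sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimod}]
Let $\mu$ be the law of $(G,\rho)$, and let $\mathscr W_r$ be the event in the statement. Take $p>0$ and a sequence of radii $r\to\infty$ along which $\mu(\mathscr W_r)\geq p$. Condition on $\mathscr W_r$. By the pigeonhole principle there exists $r'\in[3r/2,2r]$ such that $B(\rho,r')\setminus B(\rho,r'-\sqrt r)$ has $O(r^{d-1/2})$ vertices.

Let $H_r$ be the subgraph induced by $B(\rho,r')$. For large $r$ its complex $K_k$ contains $K_k(B(\rho,r))$, and its distances are at least those of $G$. Thus $\wid_{d,k}(H_r)\geq r/C$, and the random graphs $H_r$ satisfy \eqref{eq:wide} with $w=r/C$ and a different constant.

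Let $\cA$ be local. For all but $o(r^d)$ vertices $v$ of $H_r$, we have $(H_r,v)\in\cA$ if and only if $(G,v)\in\cA$. By unimodularity,
\begin{align*}
&\mu\Bigl[\mathbf 1_{\mathscr W_r}(G,\rho)\,\#\{v\in B(\rho,2r):(G,v)\in\cA\}\Bigr]\\
&\qquad=\mu\Bigl[\mathbf 1_{\cA}(G,\rho)\,\#\{v\in B(\rho,2r):(G,v)\in\mathscr W_r\}\Bigr]\leq Cr^d\mu(\cA).
\end{align*}
The inequality holds because any $v\in B(\rho,2r)$ with $(G,v)\in\mathscr W_r$ gives $|B(\rho,2r)|\leq|B(v,4r)|\leq Cr^d$.

Comparing with \eqref{eq:dom}, we find a rooted stationary sheet whose law satisfies $\mu\geq c'\nu$ for some $c'>0$. Both $c'\nu$ and $\mu-c'\nu$ are unimodular measures. Since $\mu$ is an extreme point, $\nu=\mu$.
\end{proof}

\noindent\textbf{The geometry of a sheet.} We turn to Theorem~\ref{thm:sheet}. Distances in a sheet are not assumed to have any moments, so the shape theorem of Boivin \cite{Boivin} does not apply directly. We first average over a pencil of paths, as in Semmes \cite{Semmes}, to obtain linear bounds on a set of sites of high density. We then run the usual subadditive argument on that set.

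\begin{proof}[Proof of Theorem~\ref{thm:sheet}]
We work with the stationary law. By ergodic decomposition we may assume that it is ergodic under $\Z^d$. The sets $N(y)$ are finite and non-empty, and the ergodic theorem shows that
\[
M(a)=\sup_{i\geq0}\ (2i+1)^{-d}\sum_{y\in\Z^d,\ |y-a|\leq i}|N(y)|
\]
is almost surely finite for every site $a$. We claim that for distinct sites $a$ and $b$,
\begin{equation}\label{eq:pencil}
d_G(N(a),N(b))\leq3^{d+1}|a-b|\,\bigl(M(a)+M(b)\bigr).
\end{equation}
Put $\ell=|a-b|$ and choose $z$ uniformly from $Q(\frac{a+b}2,\ell)$. Lifting the path $[a,z]\cup[z,b]$ shows that the left side of \eqref{eq:pencil} is at most $|N([a,z])|+|N([z,b])|$. For $0\leq i\leq2\ell$, let $y_i$ be a site nearest to $a+\frac{i}{2\ell}(z-a)$. Every point of $[a,z]$ is at distance less than $1$ from some $y_i$, so $N([a,z])\subseteq\bigcup_iN(y_i)$. For $i\geq1$, the site $y_i$ lies within distance $i$ of $a$ and takes each value with probability at most $i^{-d}$. So the mean of $|N(y_i)|$ over $z$ is at most $3^dM(a)$, and this is also true for $i=0$. Summing over $i$ and treating $[z,b]$ in the same way proves \eqref{eq:pencil}.

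For a large integer $T$, let $\Gamma_T$ be the set of sites $a$ with $M(a)\leq T$ and $\diam N(a)\leq T$. Since $G$ is connected, $\Gamma_T\uparrow\Z^d$ as $T\to\infty$. For distinct $a,b\in\Gamma_T$, let $D_0(a,b)$ be the largest distance between a vertex of $N(a)$ and a vertex of $N(b)$, and put $D_0(a,a)=0$. This satisfies the triangle inequality, and $D_0(a,b)\leq\beta|a-b|$ with $\beta=3^{d+2}T$ by \eqref{eq:pencil}. Consequently
\[
D(y,y')=\min\Bigl\{\beta|y-y'|,\ \inf_{a,b\in\Gamma_T}\bigl(\beta|y-a|+D_0(a,b)+\beta|b-y'|\bigr)\Bigr\}
\]
is a stationary pseudometric on $\Z^d$ that extends $D_0$. Since $F$ is $2$-Lipschitz, we have
\[
\tfrac12|y-y'|-4\leq D(y,y')\leq\beta|y-y'|.
\]

By Kingman's theorem, $\|y\|=\lim_nD(0,ny)/n$ exists almost surely for each site $y$. The upper bound on $D$ makes this limit invariant under all translations, so it is constant and equals $\lim_n\E D(0,ny)/n$. It is therefore symmetric, homogeneous and subadditive, and extends to a norm with $\|y\|\geq|y|/2$. Approximating by finitely many rational directions gives $D(0,y)=\|y\|+o(|y|)$ almost surely.

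Given $\eta>0$, choose $R$ so that with positive probability $|D(0,y)-\|y\||\leq\eta|y|+R$ for all $y$. By the ergodic theorem, the sites from which the translated estimate holds are $o(r)$-dense in $[-2r,2r]^d$. Since $D$ is Lipschitz and $\eta$ is arbitrary, $D(y,y')=\|y-y'\|+o(r)$ uniformly on this box. Hence, almost surely,
\begin{equation}\label{eq:shape}
d_G(u,v)=\|F(u)-F(v)\|+o(r)\quad\text{uniformly for }u,v\in F^{-1}\bigl(\Gamma_T\cap[-2r,2r]^d\bigr).
\end{equation}
The norm does not depend on $T$, because the sets $\Gamma_T$ are nested and each is $o(r)$-dense in the box.

Now let $\rho\in F^{-1}(0)$, and take $T$ large enough that $0\in\Gamma_T$. Put $\theta=\E|F^{-1}(0)|$ and $\theta_T=\E[|F^{-1}(0)|\mathbf 1(0\in\Gamma_T)]$, so that $\theta_T\uparrow\theta$. By the ergodic theorem, the measure giving mass $r^{-d}$ to $F(v)/r$ for each vertex $v$ converges vaguely to $\theta$ times Lebesgue measure.

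The sets $B(\rho,r)$ and $\{v:\|F(v)\|\leq r\}$ both lie in $F^{-1}([-2r,2r]^d)$. That set has $(4^d(\theta-\theta_T)+o(1))r^d$ vertices outside $F^{-1}(\Gamma_T)$. Inside $F^{-1}(\Gamma_T)$, by \eqref{eq:shape}, the two sets differ only at vertices with $\|F(v)\|=r+o(r)$, of which there are $o(r^d)$. Letting $T\to\infty$ shows that their symmetric difference has size $o(r^d)$. This proves item 2, with limit $\theta\operatorname{vol}(\BB_{\|\cdot\|})$.

It also shows that if $v$ is uniform in $B(\rho,r)$, then $F(v)/r$ converges in law to a uniform point $z$ of $\BB_{\|\cdot\|}$. We may couple $v$ and $z$ so that $\|F(v)/r-z\|\to0$ in probability. For $\eta>0$, the relation
\[
\bigl\{(v,z)\in B(\rho,r)\times\BB_{\|\cdot\|}:F(v)\in\Gamma_T,\ \|F(v)/r-z\|\leq\eta\bigr\}
\]
contains $(\rho,0)$ and has distortion at most $2\eta+o(1)$. Its mass tends to $1$ as $r\to\infty$ and then $T\to\infty$. This proves item 1.

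For item 3, we have $Z=\E\sum_{v\in F^{-1}(0)}\deg(v)<\infty$. Give the sites independent uniform marks; this preserves ergodicity and rules out translational symmetries. Let $\omega_v$ be the marked configuration translated by $-F(v)$ and rooted at $v$. Bias the rooted law by $\deg(\rho)$, which gives an equivalent measure $\widehat\P$. Under $\widehat\P$ the chain $(\omega_{X_n})$ is stationary and reversible, and it is ergodic because $G$ is connected. The increment $F(X_{n+1})-F(X_n)$ is a bounded antisymmetric function of consecutive states. So Theorem~\ref{thm:KV} applies, and it remains to show that $\Sigma$ is non-degenerate.

Let $a\in\R^d$, let $\psi$ be bounded, and put $f(v)=a\cdot F(v)+\psi(\omega_v)$. A lift of the segment $[0,ne_i]$ shows that
\[
\sum_{s=0}^n\ \sum_{u\in N(se_i)}\ \sum_{v\sim u}|f(u)-f(v)|\geq|a_i|n-O(1).
\]
Taking expectations, dividing by $n$ and letting $n\to\infty$ gives $9^dZ\,\widehat\E|f(X_1)-f(X_0)|\geq|a_i|$. By Cauchy-Schwarz, $a\cdot\Sigma a\geq(9^dZ)^{-2}|a|^2$.
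\end{proof}

The theorem on finite graphs now follows by compactness.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
For integer $r$, let $\mathcal E_r(G,v)=\inf_{\|\cdot\|}\dGP(\BB_r(G,v),\BB_{\|\cdot\|})$. This depends only on the ball of radius $2r$, so $\{\mathcal E_r<\delta\}$ is a local set. Put $w_n=(|V_n|/C)^{1/d}$ and $c=9^{-d}c_1/(2C)$, with $c_1$ as after \eqref{eq:wide}.

Fix $\delta>0$ and $R<\infty$. We claim that for all large $n$ there exists $r\in[R,\log|V_n|]$ such that at least $c|V_n|$ vertices satisfy $\mathcal E_r(G_n,v)<\delta$. If not, apply Lemma~\ref{lem:limit} to a subsequence along which this fails. By Theorem~\ref{thm:sheet}, the resulting law satisfies $\nu(\mathcal E_r<\delta)>1/2$ for some $r\geq R$. Then \eqref{eq:dom} gives more than $c|V_n|$ such vertices for infinitely many $n$ in the subsequence, a contradiction. Letting $\delta\to0$ and $R\to\infty$ slowly with $n$ completes the proof.
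\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For item 1, let $w=\wid_{d,1}(G_n)$ and restrict a cover witnessing this width to the manifold. An edge loop in a vertex set of diameter at most $w$ is a product of loops of length at most $2w+1$. If $2w+1$ were less than the systole, every loop in a member of the cover would be contractible in the manifold. The classifying map would then factor, up to homotopy, through a complex of dimension $d-1$, which is impossible for an essential manifold \cite[Appendix 1]{Gromov83}. So $2w+1$ is at least the systole, and \eqref{eq:hyp} holds for large $n$.

For item 2 we verify the hypotheses of Lemma~\ref{lem:limit} directly. A planar graph with no $g\times g$ grid minor has treewidth at most $6g-5$ \cite{RST}. So for large $n$, the graph $G_n$ has the grid $\{-2s,\dots,2s\}^2$ as a minor, where $s=\lfloor\operatorname{treewidth}(G_n)/25\rfloor$. Enlarge the connected branch sets so that they partition $V_n$, and let $\pi(v)$ be the site whose branch set contains $v$.

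The quotient graph is planar and contains the grid. The grid is a subdivision of a $3$-connected graph, so its embedding in the sphere is unique. Hence each edge of the quotient joins two corners of a unit square or two boundary sites. Define $F_n(v)$ by truncating each coordinate of $\pi(v)$ to have absolute value at most $2s-|\pi(v)|$. The truncation is $1$-Lipschitz, is the identity on $[-s,s]^2$, and vanishes on the boundary of the grid. So $F_n$ is a coordinate map.

Since the branch sets are connected, every site in $[-s/2,s/2]^2$ is $\lfloor\sqrt s\rfloor$-covered for large $n$. Lemma~\ref{lem:limit} therefore applies with $\sigma_n=s^2/2$, which is at least a constant multiple of $|V_n|$. This is all that the proofs of Theorems~\ref{thm:finite} and \ref{thm:BS} require.
\end{proof}

\begin{remark}
The constant $c$ given by the proof is far from the bound of order $1/C$ that one would expect from the case $d=1$. We do not know whether $c=c_{d,k}/C$ is possible in general, nor whether the convergence in item 3 of Theorem~\ref{thm:sheet} holds almost surely.
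\end{remark}

\end{document}
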